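# The Lebesgue decomposition of sparse random graph spectra and Anderson localization on Galton–Watson trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the limiting spectral measure of the Erdős–Rényi graph $G(n,c/n)$ has no singular continuous part for any $c$, and has a nonzero absolutely continuous part exactly when $c>1$. We also prove that the adjacency operator of the limiting tree has pure point spectrum at all energies when $c$ is slightly larger than $1$, and at high energies for every $c$. The results extend to configuration models and to percolation on regular trees. The main tool is a Wegner estimate for discrete disorder, in which branching replaces the usual assumption that the disorder has a density.

## 1. Introduction

Bordenave and Lelarge [6] showed that the eigenvalue distribution of a sparse random graph converges to the expected spectral measure at the root of a Galton–Watson tree. They characterized this limit by a recursive distributional equation. The equation does not reveal what kind of measure the limit is, or whether the states of the tree are localized.

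Write $\mu_c$ for the limit for $G(n,c/n)$. The best previous results are as follows.

- The atoms of $\mu_c$ are the totally real algebraic integers (Salez [17, 18]).
- $\mu_c$ has a non-atomic part if and only if $c>1$. The same holds for supercritical unimodular Galton–Watson trees (Bordenave, Sen and Virág [8, Theorem 1.1 and Corollary 1.7]).
- An absolutely continuous part exists for trees close to regular trees (Keller [14], Bordenave [5]), and for large $c$ (Arras and Bordenave [3]).
- Coste and Salez [12] determined the behaviour at the energy $0$. Their Problem 1 asks for the Lebesgue decomposition. To my knowledge, a singular continuous part had not been excluded for any $c>1$.
- Slightly supercritical percolation on a regular tree has no absolutely continuous spectrum (Becker and Oltman [4]). That work does not establish pure point spectrum. For Poisson trees, pure point spectrum at high energy is predicted in [3].

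### The model

Let $(N,V)$ be a random *type* taking countably many values in $\mathbb Z_{\ge0}\times\mathbb R$. Assume that it is not almost surely constant and that $1<m:=\mathbb EN<\infty$. Let $T$ be the Galton–Watson tree with root $o$ and independent types $(N_v,V_v)$, where $v$ has $N_v$ children. Put $H=A+V$, with $A$ the adjacency operator.

This covers the adjacency operator ($V=0$), the Laplacian up to sign ($V=-\deg$), and the Anderson–Bernoulli model on a regular tree.

Let $\mu_x$ be the spectral measure of $H$ at $\delta_x$, and let $\Gamma(z)=\langle\delta_o,(H-z)^{-1}\delta_o\rangle$. In Theorems 1, 3 and 4 the root may have any other countably supported type law, such as the unimodular one. The function $\Gamma$ always refers to the unmodified tree.

Let $\mathcal A$ be the countable set of eigenvalues of $A+V$ on finite trees whose potentials take allowed values. Let $\Lambda$ be $\mathcal A$ together with at most one further point, specified in Lemma 6. If $V=0$, then $\Lambda=\mathcal A$ is the set of totally real algebraic integers.

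### Results

**Theorem 1.** *The measure $\mathbb E\mu_o$ is absolutely continuous on $\mathbb R\setminus\Lambda$. In particular, it has no singular continuous part.*

Together with [8, 17], this gives for every $c>0$
$$\mu_c=\sum_{\lambda\in\mathcal A}\mu_c(\{\lambda\})\,\delta_\lambda+f_c(E)\,dE,\qquad f_c\ne0\iff c>1 .$$
Likewise, for percolation on a regular tree, the threshold for an absolutely continuous part of the mean spectral measure, considered in [5], equals $p_c$.

Finite and regular trees being classical, none of the adjacency or Laplacian limits in [6, Theorem 2] has a singular continuous part. Nor does the density of states of the Anderson–Bernoulli model on a regular tree of degree at least $3$, at any disorder. On $\mathbb Z$ the last statement is false [10].

Theorem 1 follows from a Wegner estimate.

**Theorem 2.** *For every $\epsilon>0$ there is an event $\mathcal G\subset\{|T|=\infty\}$, with $\mathbb P(|T|=\infty,\ \mathcal G^c)\le\epsilon$, such that for every $E\notin\Lambda$,*
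$$\limsup_{\eta\downarrow0}\ \sup_{\operatorname{Im}\zeta>0}\ \mathbb E\Big[\mathbf 1_{\mathcal G}\operatorname{Im}\frac{-1}{\zeta+\Gamma(E+i\eta)}\Big]<\infty .$$

The bound depends on $E$, but the event does not. This is enough for spectral averaging, and gives a criterion of Simon–Wolff type [20].

**Theorem 3.**

(a) *Let $I$ be a Borel set. Suppose that for almost every $E\in I$, almost surely $\operatorname{Im}\Gamma(E+i\eta)=O(\eta)$. Then almost surely $H$ has pure point spectrum in $I$.*

(b) *Let $\Sigma=\{E:\mathbb P(\operatorname{Im}\Gamma(E+i0)>0)>0\}$. Almost surely $H$ has no singular spectrum in $\Sigma\setminus\Lambda$.*

(c) *Almost surely, every eigenvalue outside $\Lambda$ is simple and its eigenfunction vanishes nowhere.*

Write $|x|$ for the depth of $x$. Say that $H$ is *localized in $I$* if it has pure point spectrum in $I$, and each eigenfunction with eigenvalue in $I\setminus\Lambda$ satisfies $\sum_xe^{\kappa|x|}|\psi(x)|^2<\infty$ for some $\kappa>0$.

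**Theorem 4.** *Let $V=0$.*

(a) *For every $\beta>0$ there is $\epsilon>0$ with the following property. If $\mathbb P(N=k)\ge\beta$ for $k=0,1,2$ and $m<1+\epsilon$, then $A$ is almost surely localized in $\mathbb R$.*

(b) *For every offspring law there is $E_0<\infty$ such that $A$ is almost surely localized in $\{|E|>E_0\}$.*

Part (a) applies, with one absolute $\epsilon$, to Poisson trees and to percolation on all regular trees. For Poisson trees the spectrum is unbounded, so (b) and [3] show that localized and extended phases coexist for large $c$. We do not locate a mobility edge, and we make no claim about eigenvectors of the finite graphs.

### Method

We replace the complex recursion by a real one using Cauchy variables, as in Lloyd's model [16]. Section 3 proves tightness by mass transport, inspired by [18]. Section 4 shows that branching produces many independent fluctuations at every scale. This gives Fourier decay, and then uniformly integrable densities. Decompositions into independent increments at a given scale are also used for Furstenberg measures [15].

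Section 5 upgrades uniform integrability to boundedness, using unique continuation and a form of anchored expansion [11]. The use of Sperner's theorem and unique continuation for discrete disorder goes back to [9, 13]. Section 7 combines fractional moments [1] with the $L^2$ method of [19]. The comparison there between a side leaf and no side branch also appears in [4].

## 2. A real recursion

Let $\varphi(s)=\mathbb Es^N$, let $q$ be the extinction probability, and put $p=1-q$. Let $T_v$ be the subtree of descendants of $v$. Call $v$ *live* if $T_v$ is infinite, and let $\mathcal L_r$ be the set of live vertices at depth $r$. On survival, $|\mathcal L_r|\to\infty$ almost surely.

The operator $H$ is essentially self-adjoint, by the argument of [7]. Choose $D$ with $\mathbb E[N;N>D]<1$. Start from a ball and repeatedly add the children of vertices having more than $D$ children. This almost surely gives a finite set $F$ whose boundary edges form an operator of norm at most $\sqrt D$. If $u\in\ell^2$ and $Hu=\pm iu$, then $\|\mathbf 1_Fu\|^2\le\sqrt D\|u\|\|\mathbf 1_{F^c}u\|$. Letting the ball grow gives $u=0$. The same proof applies to all subtrees.

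Let $z=E+i\eta$ with $0<\eta\le1$. Let $\Gamma_v$ be the Green function of $T_v$ at $v$, and $G_x$ that of $T$ at $x$. For $y\sim x$, let $\Gamma_{y\to x}$ be the Green function at $y$ after $x$ is removed. The Schur formula gives
$$\Gamma_v=\frac{-1}{z-V_v+\sum_{w\text{ child of }v}\Gamma_w},\qquad G_x=\frac{-1}{z-V_x+\sum_{y\sim x}\Gamma_{y\to x}}.\tag{1}$$

For $\operatorname{Im}\zeta>0$, let $\mathrm{Cau}(\zeta)$ be the law with density $\pi^{-1}\operatorname{Im}(t-\zeta)^{-1}$. Parameters add under convolution, and $t\mapsto-1/t$ sends $\mathrm{Cau}(\zeta)$ to $\mathrm{Cau}(-1/\zeta)$. Take independent $\mathrm{Cau}(i)$ variables $C_v$. There are real random variables satisfying
$$Y_v=-1/S_v,\qquad S_v=E-V_v+\eta C_v+\sum_{w\text{ child of }v}Y_w,\tag{2}$$
with $Y_v\sim\mathrm{Cau}(\Gamma_v)$ given $T$. To construct them, start from conditionally independent variables with these laws at depth $r$ and apply (2) upwards. By (1) the resulting laws are consistent in $r$, so Kolmogorov's theorem applies.

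The subtrees at the children of a vertex, decorated with $C$ and $Y$, are independent copies of the decorated tree. If all side inputs along the path $[o,x]$ are fixed, then $Y_o$ is a Möbius function of $S_x$, and
$$\partial Y_o/\partial S_x=\prod_{v\in[o,x]}Y_v^2.\tag{3}$$

Let $\nu_\eta$ be the law of $Y_o$ conditioned on survival. In Sections 3–5 the energy $E$ is fixed, and constants may depend on it.

## 3. Tightness and absence of atoms

**Lemma 5.** *If $E\notin\mathcal A$, then $\Gamma(E+i\eta)$, $Y_o$ and $1/Y_o$ are tight as $\eta\downarrow0$.*

*Proof.* It suffices to treat $\Gamma$: its tightness gives that of $Y_o$, and then that of $S_o$.

Compactify the closed upper half-plane by a half-circle of directions at infinity. Suppose that along some $\eta_n\to0$, $\Gamma$ converges in law to a limit that is infinite with positive probability. Choose a closed quadrant $Q$ of directions carrying positive mass. Values tending to infinity in $Q$ cannot cancel. So by (1) the limit is also $0$ with positive probability.

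Give the root degree $k+1$ and potential $v$ with probability proportional to $\mathbb P(N=k,V=v)/(k+1)$. This makes the marked tree unimodular. Define
$$\omega(x,y)=\frac{\operatorname{Im}\Gamma_{y\to x}}{\operatorname{Im}(-1/G_x)},\qquad\text{so that}\quad\sum_{y\sim x}\omega(x,y)\le1 .$$
Pass to a subsequence along which the tree with all marks $G,\Gamma,\omega$ converges in law. The limit is unimodular, and by Skorokhod's theorem we may assume almost sure convergence. Let $\mathcal S=\{x:|G_x|\to\infty\}$.

For an edge $xy$, put $a=\Gamma_{y\to x}$ and $b=\Gamma_{x\to y}$. Then
$$G_x=\frac b{1-ab},\qquad G_y=\frac a{1-ab}=a+a^2G_x,\qquad \omega(x,y)=\frac{\operatorname{Im}a}{\operatorname{Im}a+\operatorname{Im}(-1/b)}.$$
We establish three facts.

*All components of $\mathcal S$ are infinite.* If $x\in\mathcal S$ and $y\notin\mathcal S$, the formula for $G_y$ forces $a\to0$. On a finite component $F$, the resolvent would therefore converge to $(H_F-E)^{-1}$. This is finite because $E\notin\mathcal A$, a contradiction.

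*On edges inside $\mathcal S$, $\omega(x,y)+\omega(y,x)\to1$.* Here $(1-ab)^2/(ab)=1/(G_xG_y)\to0$, so $ab\to1$. With $t=|b|^2\operatorname{Im}a/\operatorname{Im}b$, we have $\omega(x,y)=t/(1+t)$ and $\omega(y,x)=1/(1+t|ab|^{-2})$. The claim follows.

*With positive probability, $\omega$ has a positive limit on an edge leaving $\mathcal S$.* The values entering the root are independent. So with positive probability exactly two of them, $b_i=\Gamma_{x_i\to o}$ for $i=1,2$, tend to infinity, both in $Q$. Then $G_o\to0$ and $a_i:=\Gamma_{o\to x_i}\to0$. Since $1/G_{x_i}=1/b_i-a_i$, we get $x_1,x_2\in\mathcal S$ and $o\notin\mathcal S$. By (1),
$$\operatorname{Im}a_1\ge\frac{\operatorname{Im}b_2}{|b_2+O(1)|^2}=(1+o(1))\operatorname{Im}(-1/b_2),$$
and symmetrically for $a_2$. Hence $\omega(x_1,o)+\omega(x_2,o)\ge1-o(1)$.

In the limit, the last two facts and mass transport give
$$\mathbb E[\deg_{\mathcal S}(o);o\in\mathcal S]=2\,\mathbb E\Big[\sum_{y\sim o,\ y\in\mathcal S}\omega(o,y);\ o\in\mathcal S\Big]<2\,\mathbb P(o\in\mathcal S).$$
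But an infinite unimodular graph has expected degree at least $2$ [2, Theorem 6.1]. This contradicts the first fact. ∎

**Lemma 6.** *For all $E\notin\mathcal A$, with at most one exception and none if $V=0$,*
$$\lim_{t\downarrow0}\ \limsup_{\eta\downarrow0}\ \sup_a\nu_\eta([a,a+t])=0 .$$

*Proof.* Otherwise some subsequential limit $\nu$ has an atom. Take the limit of $Y_o$ jointly with the survival indicator. By Lemma 5 it lives on $\mathbb R\setminus\{0\}$ and satisfies (2) with $\eta=0$.

Let $b$ be the largest mass of an atom of $\nu$. Given that the root has $k\ge1$ live children, the law of $S_o$ has $\nu^{*k}$ as a convolution factor. So its atoms have mass at most $b$. The mixture over $k$ has an atom of mass $b$, and $k\ge2$ has positive probability. Hence $\nu*\nu$ has an atom of mass $b$, say at $a$.

This forces $\nu(\{a-y\})=b$ for $\nu$-almost every $y$, so $\nu$ has finite support $B$. On survival, the support of $S_o$ has $|B|$ points and contains a translate of $B+B$. Since $|B+B|\ge2|B|-1$, we get $\nu=\delta_y$ with $y\neq0$.

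Thus $-1/y=E-V+Ny$ for every possible type with $N\ge1$. If a leaf type $(0,V_0)$ is possible, replacing one of several live children by that leaf gives $y=-1/(E-V_0)$. So the equation holds for all types. Two distinct types then determine $y=(V-V')/(N-N')$, and hence $E$. If $V=0$ they give $y=0$, which is impossible. ∎

Add the exceptional energy, if there is one, to $\mathcal A$ to obtain $\Lambda$. From now on $E\notin\Lambda$.

## 4. Branching gives uniformly integrable densities

By Lemmas 5 and 6 there is $K_1>1$ such that, for small $\eta$ and all real $(\alpha,\beta)\ne0$,
$$\nu_\eta\Big\{y:\ \frac{(\alpha y+\beta)^2}{\alpha^2+\beta^2}\notin[K_1^{-1},K_1]\Big\}\le\frac1{20}.\tag{4}$$
Put $\epsilon_0=1/(20(2\log_2K_1+5))$. Call a law *$(a,b)$-mobile* if it is the marginal of an exchangeable pair $(Y,Y')$ with
$$\mathbb P(a\le|Y-Y'|\le b)\ge1-\epsilon_0 .$$

The next lemma turns one fluctuation at every scale into many independent ones. The essential point is that $K$ does not depend on $J$.

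**Lemma 7.** *Let $\eta_n\to0$, and suppose $\nu_{\eta_n}$ is $(\theta_ns,s)$-mobile for all $s\in(0,1]$, where $\theta_n>0$. For every $\epsilon>0$ there is $K\ge1$ such that the following holds for every integer $J$, every positive sequence $t_n\to0$, and all large $n$.*

*Apart from a part of mass at most $\epsilon$, $\nu_{\eta_n}$ is a mixture of laws of variables $F(\sigma)$, with $\sigma$ uniform on $\{\pm1\}^J$. For each $F$ there are numbers*
$$\theta_nt_n/K\le d_1,\dots,d_J\le Kt_n$$
*such that changing $\sigma_j$ from $-1$ to $1$ increases $F$ by $(1+o(1))d_j$. The $o(1)$ is uniform in $F$, $j$ and the other signs.*

*Proof.* Condition on survival. Choose $r_0$ with $\mathbb E2^{-|\mathcal L_{r_0}|}\le\epsilon/4$. By Lemma 5, choose $K_0$ so that, with probability at least $1-\epsilon/4$,
$$K_0^{-1}\le\partial Y_o/\partial Y_v\le K_0\quad\text{for all }v\in\mathcal L_{r_0}.\tag{5}$$
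Set $K=4K_0$. Given $J$, choose $r_1$ with $\mathbb P(|\mathcal L_{r_1}|<2J)\le1/5$, and put $r=r_0+r_1$.

Let $\mathcal F$ record the types and the variables $C_v$ at depths less than $r$, the set $\mathcal L_r$, and the values $Y$ at the other vertices of depth $r$. Given $\mathcal F$, the variables $(Y_u)_{u\in\mathcal L_r}$ are independent with law $\nu_{\eta_n}$, and they determine $Y_o$.

*Proposals.* For each integer $k$ with $s_k:=2^{-k}t_n\le1$, fix an exchangeable pair witnessing $(\theta_ns_k,s_k)$-mobility. Use its transition kernel to draw a proposal $Y_u^k$ from $Y_u$, independently for all $u$ and $k$. The proposal *fails* if $|Y_u^k-Y_u|\notin[\theta_ns_k,s_k]$.

Let $v$ be the ancestor of $u$ at depth $r_0$, and put $g_u=\partial Y_v/\partial Y_u$. This has the form $(\alpha Y_u+\beta)^{-2}$, with $\alpha,\beta$ determined by the other variables. Call $u$ *spoiled* if some proposal with $g_u/4\le2^k\le4g_u$ fails.

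Condition on the other variables. By (4), outside an event of probability $1/20$, the relevant $k$ lie in a fixed set of at most $2\log_2K_1+5$ integers. So $u$ is spoiled with conditional probability at most $1/10$.

By Markov's inequality, each $v\in\mathcal L_{r_0}$ has at least $J$ unspoiled descendants in $\mathcal L_r$ with probability at least $3/5$. These events are independent. So some $v$ has this property with probability at least $1-\epsilon/4$.

*A symmetric choice of proposal.* By Lemma 5 there is $R$ such that, with probability at least $1-\epsilon/4$, all vertices of depth at most $r$ have at most $R$ children and $R^{-1}\le|Y_w|\le R$. Call this event *regular*. On it, changing each $Y_u$, $u\in\mathcal L_r$, by at most a small $h$ changes every $Y_w$ with $|w|<r$ by a factor $1+O_{r,R}(h)$. Fix $h$ so small that every $g_u$ changes by a factor of at most $2$.

Partition $\mathbb R$ into cells of length $h$. Let $k(u)$ be $\lfloor\log_2g_u\rfloor$, evaluated with each live input replaced by the midpoint of its cell. Put $Y'_u=Y_u^{k(u)}$ if this proposal is defined, does not fail, and lies in the cell of $Y_u$. Otherwise put $Y_u'=Y_u$.

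Given $\mathcal F$ and all the cells, the $k(u)$ are fixed, and the pairs $(Y_u,Y_u')$ are independent and exchangeable. Condition also on the unordered pairs. The $Y_u$ are then independent and uniform on their pairs.

On the regular event, the $k(u)$ are bounded and $g_u/4\le2^{k(u)}\le4g_u$. A selected proposal that does not fail can then leave its cell only if $Y_u$ is within $O(t_n)$ of a cell boundary. By Lemmas 5 and 6 this has probability $o(1)$. Together with (5), this shows that with probability at least $1-\epsilon$ there are $J$ vertices $u$ with
$$d_u:=\frac{\partial Y_o}{\partial Y_u}\,|Y_u-Y'_u|\in[\theta_nt_n/K,\ Kt_n],$$
and the regular event holds.

Keep those values of the conditioning for which this occurs for at least one orientation of the pairs. All pairs then have diameter $O(t_n)$, so the derivatives vary by a factor $1+o(1)$ over the box they span. Choose $J$ such pairs and condition on the orientations of the others. This gives $F$. ∎

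**Lemma 8.** *There is $\theta>0$ such that, for all small $\eta$, $\nu_\eta$ is $(\theta s,s)$-mobile for all $s\in(0,1]$.*

*Proof.* Let $\theta(\eta)$ be the supremum of the admissible $\theta$. Consider the pair obtained by resampling $Y$ within its cell, in a grid of mesh $s$.

For fixed $\eta$, the law $\nu_\eta$ has a density, and its cell averages converge to it in $L^1$. So $\mathbb P(|Y-Y'|<\theta s)\le2\theta+o(1)$ as $s\to0$. For fixed $s\le1$ and any $R$,
$$\mathbb P(|Y-Y'|<a)\le\nu_\eta(|y|>R)+(2R/s+2)\sup_x\nu_\eta([x-a,x+a]).\tag{6}$$
These two estimates show that $\theta(\eta)>0$.

Suppose that $\theta_n:=\theta(\eta_n)/2\to0$ for some $\eta_n\to0$. Choose $s_n\le1$ such that $\nu_{\eta_n}$ is not $(4\theta_ns_n,s_n)$-mobile. By (6) and Lemmas 5 and 6, $s_n\to0$.

Apply Lemma 7 with $\epsilon=\epsilon_0/2$ to obtain $K$. Choose integers $J_0$ and then $J\ge2J_0$ with
$$J_0^{-1/2}\le\epsilon_0/2,\qquad(32K^2J_0+1)(J-J_0)^{-1/2}\le\epsilon_0/2,$$
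and take $t_n=s_n/(2KJ_0)$. For large $n$, all increments of each $F$ lie in $[\theta_ns_n/(4K^2J_0),\ s_n/J_0]$.

We form an exchangeable pair by resampling a set of signs that depends only on $F$. Recall Sperner's bound: an antichain in $\{\pm1\}^j$ has measure at most $j^{-1/2}$.

Suppose at least $J_0$ of the $d_j$ are at least $16\theta_ns_n$. Resample $J_0$ of those signs. The displacement is at most $s_n$. Given the old signs, the new signs producing displacement less than $4\theta_ns_n$ form an antichain. They have probability at most $\epsilon_0/2$.

Otherwise, resample $J-J_0$ signs with $d_j<16\theta_ns_n$. The displacement is at most $32J\theta_ns_n\le s_n$. The new signs producing displacement less than $4\theta_ns_n$ contain no chain with more than $32K^2J_0+1$ elements. They are therefore a union of at most that many antichains, and have probability at most $\epsilon_0/2$.

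On the remaining part of the mixture put $Y'=Y$. This makes $\nu_{\eta_n}$ $(4\theta_ns_n,s_n)$-mobile, a contradiction. ∎

**Lemma 9.** *For every $\kappa>0$ there is $\xi_0$ such that $|\widehat\nu_\eta(\xi)|\le\kappa$ for all $|\xi|\ge\xi_0$ and all small $\eta$.*

*Proof.* Let $\eta_n\to0$ and $\xi_n\to\infty$. Apply Lemma 7 with $\theta_n=\theta$ and $t_n=1/(K\xi_n)$. Then $\theta/K^2\le\xi_nd_j\le1$, and
$$\xi_nF(\sigma)=\text{const}+\tfrac12\sum_j\xi_nd_j\sigma_j+o(1).$$
Hence $\limsup_n|\widehat\nu_{\eta_n}(\xi_n)|\le\epsilon+\cos^J(\theta/(2K^2))$. Let $J\to\infty$ and then $\epsilon\to0$. ∎

**Proposition 10.** *For every $\epsilon>0$ there is $M\ge1$ such that, for all small $\eta$, there is an event $\mathcal H\subset\{|T|=\infty\}$ of the decorated tree with $\mathbb P(\mathcal H)\ge p-\epsilon$ and*
$$\mathbb P(Y_o\in B,\ \mathcal H)\le M|B|\quad\text{for all Borel sets }B.$$

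*Proof.* Assume $\epsilon<p$. Choose $r$ so that, with probability at least $p-\epsilon/4$, at least two vertices of $\mathcal L_r$ survive independent thinning with probability $1/2$. By Lemma 5, choose $D$ and $\delta<1$ so that the event
$$\mathcal B=\{N_v\le D\text{ and }|Y_v|\ge\delta\text{ for all }|v|<r\}$$
has probability at least $1-\epsilon/4$.

Let $\mathcal H_0=\mathcal B\cap\{|T|=\infty\}$. Let $\mathcal H_{j+1}$ be the event that $\mathcal B$ holds, $|\mathcal L_r|\ge2$, and the subtree at some $u\in\mathcal L_r$ satisfies $\mathcal H_j$. By induction, $\mathbb P(\mathcal H_j)\ge p-\epsilon/2\ge p/2$.

Let $f_j$ be the density of $Y_o$ on $\mathcal H_j$. The density of $S_o$ is at most $1/(\pi\eta)$, so $f_0\le1/(\pi\eta\delta^2)$ and $f_0\in L^2$.

On $\mathcal H_{j+1}$, the path to $u$ has a live side child. There are at most $rD^{r+1}$ choices for the path and this child. Fix one, and condition on the types of the strict ancestors of $u$. The density of $Y_o$ is then dominated by the result of applying to $f_j$, alternately, $r$ convolutions with subprobability measures and $r$ inversions $S\mapsto-1/S$ restricted to $|S|\le1/\delta$. One of the convolutions has $\nu_\eta$ as a factor.

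Convolutions contract $L^2$, and each restricted inversion has $L^2$ norm at most $1/\delta$. By Lemma 9 and Plancherel's theorem, $\|f*\nu_\eta\|_2\le\kappa\|f\|_2+\sqrt{\xi_0}$ when $\|f\|_1\le1$. Therefore
$$\|f_{j+1}\|_2\le rD^{r+1}\delta^{-r}\big(\kappa\|f_j\|_2+\sqrt{\xi_0}\big).$$
Choose $\kappa$ so that the coefficient of $\|f_j\|_2$ is $1/2$. For $j$ large, depending on $\eta$, we get $\|f_j\|_2\le M_1$ with $M_1$ independent of $\eta$. Take $\mathcal H=\mathcal H_j\cap\{f_j(Y_o)\le M\}$ with $M\ge2M_1^2/\epsilon$. ∎

## 5. Proof of Theorem 2

By (3), we need a vertex satisfying $\mathcal H$ whose influence on $Y_o$ is not too small. We first construct a geometric event, independent of $E$, on which this influence cannot be blocked.

### 5.1 The event $\mathcal G$

We will declare finitely many types *ordinary* and the others *exceptional*. A *labelled subtree* is a finite subtree $U\ni o$ in which each vertex has one of three labels:

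- *full*: all its children are in $U$;
- *thin*: at most one of its children is in $U$;
- *stop*: it is exceptional and none of its children is in $U$.

Let $t(U)$ and $e(U)$ count the thin and stop vertices.

Fix $s\in(q,1)$ with $s\le q+\epsilon$. Since $\varphi(s)<s$, we can choose $\gamma\in(0,1)$, and then an integer $L$ and the ordinary types, so that
$$\gamma^{-1/L}\big[\varphi(s)+\gamma(1+m)+\gamma^{-1}\mathbb P(o\text{ exceptional})\big]\le s .$$
Give $U$ the weight $\gamma^{t(U)-e(U)-|U|/L}$. Decomposing at the root and inducting on the height shows that the expected total weight of all labelled subtrees is at most $s$.

Let $\mathcal G$ be the event that all weights are less than $1$, that is,
$$t(U)>e(U)+|U|/L\quad\text{for every labelled subtree }U.\tag{7}$$
Then $\mathbb P(\mathcal G)\ge1-s\ge p-\epsilon$. A finite $T$ with all vertices labelled full violates (7), so $\mathcal G\subset\{|T|=\infty\}$.

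### 5.2 Unique continuation

Fix $E\notin\Lambda$. Let $D\ge1$ be an integer bounding $N$ and $|V|$ on ordinary types. Choose $0<\delta\le1/(4(|E|+D))$ so that $E$ is at distance more than $4D\delta$ from the spectrum of every tree with fewer than $2L$ vertices and ordinary potentials.

Call $v$ *wide* if $|Y_v|\ge\delta$, and *narrow* otherwise. Call it *noisy* if $|\eta C_v|\ge\delta^2\max(1,|S_v|)$.

Suppose $v$ is narrow, ordinary and not noisy. By (2), the sum of the values at its children has modulus at least $|S_v|/2$. So we can select a child $w$ with
$$|Y_vY_w|\ge1/(2D)\ge\delta,\qquad|S_w|\le2D\delta .\tag{8}$$
In particular, $w$ is wide.

Build a subtree $\mathcal X$ starting from $o$. At an exceptional or noisy vertex, add no children. At any other vertex, add all children if it is wide, and the selected child if it is narrow. Induction using (8) gives
$$\prod_{v\in[o,x]}|Y_v|\ge\delta^{|x|}\min(1,|Y_x|)\qquad(x\in\mathcal X).\tag{9}$$

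The *cluster* of a selected child $w$ is its connected component among the wide vertices of $\mathcal X$. Different selected children have disjoint clusters.

**Claim A.** *Each cluster has at least $2L$ vertices, or contains an exceptional or noisy vertex.*

Suppose a cluster $F$ with top vertex $w$ does neither. Then all children of its vertices that lie outside $F$ are narrow. Define $\psi$ on $F$ by $\psi(w)=1$ and $\psi(v)=-Y_v\,\psi(\text{parent of }v)$. By (2),
$$((H_F-E)\psi)(v)=\psi(v)\Big(\eta C_v+\sum_{u\text{ child of }v,\ u\notin F}Y_u-\mathbf 1_{v=w}S_w\Big).$$
The bracket has modulus at most $\delta+D\delta+2D\delta\le4D\delta$. This contradicts the choice of $\delta$ and proves the claim.

Now apply Proposition 10 with an error $\epsilon_1<1/D$ so small that
$$2D\delta^{-2}(D\epsilon_1)^{1/(4L)}<1.\tag{10}$$
Call a vertex *smooth* if its decorated subtree satisfies $\mathcal H$. Call it *rough* if it is live and not smooth. A *source* is a vertex of $\mathcal X$ that is noisy, or is ordinary and wide with a smooth child.

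For $x$ at depth $k$, let $\mathcal R_x$ be the event that at least $k/(4L)-L-1$ strict ancestors of $x$ are ordinary and have a rough child off the path $[o,x]$. The side subtrees are independent, so
$$\mathbb P(\mathcal R_x)\le2^k(D\epsilon_1)^{k/(4L)-L-1}.\tag{11}$$

**Claim B.** *On $\mathcal G$, if $x\in\mathcal X$ and there is no source at depth less than $k=|x|$, then $\mathcal R_x$ holds.*

Let $a$ be the number of narrow strict ancestors of $x$. Let $b$ be the number of wide strict ancestors having a live child off the path. These children are rough, because their parents are not sources.

Form a labelled subtree $U$ containing $[o,x]$. Label $x$ and these $a+b$ ancestors thin. The remaining ancestors have only finite side subtrees. Include those subtrees down to their first exceptional vertices, label the latter stop, and label everything else full.

Consider the $a$ clusters that start just below the narrow ancestors. At most $b+1$ of them contain a thin vertex. The others lie in $U$. Among these, at most $|U|/(2L)$ have at least $2L$ vertices, and at most $e(U)$ contain an exceptional vertex.

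By Claim A, each remaining cluster contains a noisy vertex, which has depth at least $k$. Its top vertex therefore lies on the path at depth greater than $k-2L$. So there are at most $2L$ remaining clusters, and
$$a\le b+1+|U|/(2L)+e(U)+2L .$$
By (7), $a+b+1>e(U)+|U|/L$. Hence $2b+2+2L>|U|/(2L)\ge k/(2L)$, which proves the claim.

**Claim C.** *Almost surely on $\mathcal G$, there is a source.*

Suppose there is none. If $\mathcal X$ were finite, label its exceptional vertices stop, its other narrow vertices thin, and the rest full. Claim A gives $t\le e+|\mathcal X|/(2L)$, contradicting (7).

So $\mathcal X$ reaches every depth $k$. Write vertices as words of child indices. By Claim B, $\mathcal R_x$ holds for some $x\in\{1,\dots,D\}^k$. By (10) and (11), the probability of this tends to $0$, proving the claim.

### 5.3 The density bound

On $\mathcal G$, a source $x$ of minimal depth satisfies $\mathcal R_x$. We take a union bound over its depth $k$, its position in $\{1,\dots,D\}^k$, and the input that makes it a source. That input is either $\eta C_x$ or the value $Y_w$ at one of at most $D$ children.

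Condition on the types along $[o,x]$, on the other variables $C_v$ along the path, and on the other decorated side subtrees. This determines $\mathcal R_x$ and leaves the law of the chosen input unchanged. Now $Y_o$ is a Möbius function of that input. Where $x\in\mathcal X$, its derivative is at least $\delta^{2k}\min(1,Y_x^2)$, by (3) and (9).

If the input comes from a smooth child, its density is at most $M$, and $|Y_x|\ge\delta$. If the input is $\eta C_x$, its density at a value $t$ making $x$ noisy is at most $t^{-2}\le\delta^{-4}\min(1,Y_x^2)$. In both cases the contribution to the conditional density of $Y_o$ is at most $M\delta^{-2k-4}$.

So for small $\eta$ the density of $Y_o$ on $\mathcal G$ is at most
$$M'=\sum_{k\ge0}(D+1)D^k\,2^k(D\epsilon_1)^{k/(4L)-L-1}M\delta^{-2k-4},$$
which is finite by (10). Convolve this density with $\mathrm{Cau}(\zeta)$ and evaluate at $0$. The result is $\pi^{-1}\mathbb E[\mathbf 1_{\mathcal G}\operatorname{Im}(-1/(\zeta+\Gamma))]$, and it is at most $M'$. ∎

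## 6. Spectral averaging

**Lemma 11.** *Let $y$ be a child of $x$. Let $B$ be a jointly measurable random set of Lebesgue measure zero, determined by the marked tree outside $T_y$. Then $\mu_x(B\setminus\Lambda)=0$ almost surely on the event that $y$ is live.*

*Proof.* Condition on the tree outside $T_y$. By (1), $G_x=-1/(\zeta(z)+\Gamma_y)$ with $\zeta(z)$ fixed in the upper half-plane. Average $\mathbf 1_{\{T_y\in\mathcal G\}}\mu_x$ over $T_y$. By Theorem 2, the Poisson integral of this average stays bounded as $\eta\downarrow0$ at every $E\notin\Lambda$.

The singular part of a measure is carried by the points where its Poisson integral tends to infinity. So the average is absolutely continuous off $\Lambda$, and it vanishes on $B\setminus\Lambda$. Let $\epsilon\to0$ in Theorem 2. ∎

**Proof of Theorem 1.** Let $B$ be a deterministic null set disjoint from $\Lambda$. If $T$ is finite, then $\mu_o$ is carried by $\mathcal A$. Otherwise $o$ has a live child, and Lemma 11 applies. Thus $\mu_o(B)=0$ almost surely. ∎

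**Proof of Theorem 3.** Call a vertex *branching* if it has at least two live children. We first show that it suffices to prove (a) and (b) for the measures $\mu_x$ at branching vertices.

Let $P$ be a spectral projection of $H$ onto a set disjoint from $\mathcal A$, and suppose $P\delta_x=0$ for all branching $x$. Almost surely, removing the branching vertices leaves only finite components. Let $F$ be one, and let $\chi$ be the characteristic polynomial of $H_F$. For $u\in F$, the Cayley–Hamilton theorem shows that $\chi(H)\delta_u$ is a linear combination of vectors $H^j\delta_x$ with $x$ branching. So $\chi(H)P\delta_u=0$. The roots of $\chi$ lie in $\mathcal A$, so $P\delta_u=0$. Hence $P=0$.

(a) Let $x$ be branching. For $y\sim x$, let $B_y$ be the set of $E\in I$ at which $\operatorname{Im}\Gamma_{y\to x}$ is not $O(\eta)$. For a child $y$, this is a null set by the hypothesis and Fubini's theorem. For the parent, the same follows by induction along the path from $o$. Here one uses
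$$\operatorname{Im}\Gamma_{y\to x}=|\Gamma_{y\to x}|^2\Big(\eta+\sum_{w\sim y,\ w\ne x}\operatorname{Im}\Gamma_{w\to y}\Big)$$
and the existence of finite boundary values almost everywhere.

Each $B_y$ is determined outside the subtree of some live child of $x$. By Lemma 11, $\mu_x(B_y\setminus\Lambda)=0$. So at $\mu_x$-almost every $E\in I\setminus\Lambda$, the Herglotz function $h=-1/G_x$ satisfies $\operatorname{Im}h(E+i\eta)=O(\eta)$. Its integral representation then gives $h(E+i\eta)=h(E)+O(\eta)$ with $h(E)$ real.

If $h(E)\ne0$, then $\operatorname{Im}G_x\to0$, and such points carry no $\mu_x$-mass. If $h(E)=0$, then $\eta|G_x|$ is bounded below, so $E$ is an atom. Thus $\mu_x$ is pure point in $I$.

(b) For almost every $E$, the boundary values in (1) are almost surely finite and nonzero. Then $\Gamma(E+i0)$ is real exactly when the values at all children are real. The probability of this is a fixed point of $\varphi$, so for $E\in\Sigma$ it equals $q$.

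Hence, for a live child $y$ of $x$, we have $\operatorname{Im}\Gamma_y(E+i0)>0$ on $\Sigma$ outside a null set determined by $T_y$. Averaging over a second live child shows that $\mu_x$ does not charge this null set off $\Lambda$. On the rest of $\Sigma$, $|G_x|\le1/\operatorname{Im}\Gamma_y$ stays bounded, so there is no singular mass.

(c) Suppose a nonzero eigenfunction vanishes somewhere. Then it vanishes at a vertex $v$ where it is nonzero at some neighbour. By the eigenvalue equation it is nonzero at two neighbours, at least one of which is a child $y$ of $v$. Its restrictions to the two branches are eigenfunctions of those branches. So their root spectral measures share an atom.

The branches are independent, and by Theorem 1 a fixed $E\notin\Lambda$ is almost surely not an atom for $T_y$. So the shared atom lies in $\Lambda$. Finally, an eigenspace of dimension at least two would contain a nonzero function vanishing at $o$. ∎

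## 7. Proof of Theorem 4

Now $V=0$. For real $E\notin\mathcal A$, let $G^R(x,y)$ be the Green function of the unmodified tree cut at depth $R$.

### 7.1 A sufficient estimate

It suffices to prove, for each compact interval $I$ in the energy region, that there are $C,\kappa>0$ with
$$\int_I\mathbb E\sum_{|x|=n}|G^R(o,x)|^{1/4}\,dE\le Ce^{-\kappa n}\qquad\text{for all }n\le R.\tag{12}$$

Indeed, by Fatou's lemma, for almost every $E\in I$ and almost surely, $\sum_xe^{\kappa|x|/2}|G^R(o,x)|^{1/4}$ is bounded along a subsequence of $R$. A pointwise limit $u$ satisfies
$$(A-E)u=\delta_o,\qquad\sum_xe^{\kappa|x|}|u(x)|^2<\infty .\tag{13}$$
So $\operatorname{Im}\Gamma(E+i\eta)\le\eta\|u\|^2$, and Theorem 3(a) gives pure point spectrum in $I$.

Next let $\psi$ be an eigenfunction with eigenvalue $E\in I\setminus\mathcal A$. Choose $r$ with $|\mathcal L_r|\ge2$. For $v$ at depth $r$, let $B_v\subset I$ be the null set on which the subsequential bound above fails for $T_v$. By Theorem 3(c), $E$ is an atom of every $\mu_x$. Lemma 11, applied to a live vertex at depth $r$ other than $v$, gives $E\notin B_v$.

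Let $u_v$ solve (13) on $T_v$. Then $\psi|_{T_v}+\psi(\text{parent of }v)\,u_v$ lies in the kernel of $A_{T_v}-E$. It is orthogonal to $\delta_v=(A_{T_v}-E)u_v$, so it is zero by Theorem 3(c). Hence $\psi$ decays as required.

### 7.2 Transfer matrices

Write $\mathbb E\sum_{|x|=n}=m^n\widehat{\mathbb E}$. Under $\widehat{\mathbb P}$ there is a path $o=x_0,\dots,x_n=x$. Independently, each $x_j$ with $j<n$ has $k-1$ side children with probability $k\,\mathbb P(N=k)/m$. The side children and $x_n$ carry independent Galton–Watson trees.

Let $W_j$ be $E$ plus the sum of the truncated values $\Gamma_w$ over the children $w$ of $x_j$ off the path. The $W_j$ are independent. Put
$$\Phi=\Phi_0\cdots\Phi_n,\qquad\Phi_j=\begin{pmatrix}W_j&-1\\1&0\end{pmatrix}=\begin{pmatrix}1&W_j\\0&1\end{pmatrix}\iota,\qquad\iota=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
Cramer's rule gives
$$|G^R(o,x)|=1/|\Phi_{11}|,\quad|G^R(o,o)|=|\Phi_{21}/\Phi_{11}|,\quad|G^R(x,x)|=|\Phi_{12}/\Phi_{11}| .$$
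Since $\det\Phi=1$, it follows that
$$|G^R(o,x)|\le\|\Phi\|^{-1}\big(1+|G^R(o,o)|+|G^R(x,x)|+|G^R(o,x)|\big)^2 .$$

For a finite symmetric matrix, Boole's identity states that $|\{E:|\langle f,(A-E)^{-1}f\rangle|>t\}|=2\|f\|^2/t$. By polarization, $\int_I|G^R(u,v)|^{2/3}dE\le C_I$ for every tree. So for any event $\mathcal E$ not depending on $E$, Hölder's inequality gives
$$\int_I\widehat{\mathbb E}\big[|G^R(o,x)|^{1/4}\mid\mathcal E\big]dE\le C_I'\sup_{E\in I\setminus\mathcal A}\widehat{\mathbb E}\big[\|\Phi\|^{-1}\mid\mathcal E\big]^{1/4}\le C_I' .\tag{14}$$

The group $SL_2(\mathbb R)$ acts unitarily on $L^2(\mathbb R)$ by $\mathsf U_gf=|(g^{-1})'|^{1/2}f\circ g^{-1}$. The unit vector $f_0(t)=(\pi(1+t^2))^{-1/2}$ satisfies $\mathsf U_gf_0\ge\|g\|^{-1}f_0$. Let $\mathsf K_j$ be convolution with the law of $W_j$. Then
$$\widehat{\mathbb E}\|\Phi\|^{-1}\le\big\|\mathsf K_0\mathsf U_\iota\mathsf K_1\mathsf U_\iota\cdots\mathsf K_n\mathsf U_\iota\big\| .\tag{15}$$
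The same holds under any conditioning that keeps the $W_j$ independent. All factors are contractions.

**Lemma 12.** *Let $\mathsf K,\mathsf K'$ be convolutions with probability measures, let $g\in SL_2(\mathbb R)$, and let $t>0$.*

(i) *If $|g_{21}|\ge1/t$ and both measures give mass at most $a$ to every interval of length $2t$, then $\|\mathsf K\mathsf U_g\mathsf K'\|\le2\sqrt a$.*

(ii) *If $|g_{21}|=1/t$ and each measure is uniform on two points at distance $t$, then $\|\mathsf K\mathsf U_g\mathsf K'\|\le\rho$, for an absolute constant $\rho<1$.*

*Proof.* Up to translations on either side, $g$ is the map $y\mapsto-1/(g_{21}^2y)$. So it sends the complement of an interval $B$ of length $2t$ into an interval $B'$ of length $2t$. Thus $\mathsf U_g=\mathsf U_g\mathbf 1_B+\mathbf 1_{B'}\mathsf U_g\mathbf 1_{B^c}$. In (i), Jensen's inequality gives $\|\mathbf 1_B\mathsf K'\|\le\sqrt a$, and by duality $\|\mathsf K\mathbf 1_{B'}\|\le\sqrt a$.

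In (ii), translate and rescale so that $g=\iota$ and both measures are uniform on $\{0,1\}$. Suppose the norm is $1$. By the parallelogram law, there are unit vectors $f_n$ such that both $f_n$ and $\mathsf U_\iota f_n$ are asymptotically invariant under translation by $1$. Both then have $L^2$ mass tending to $0$ on $[-1,1]$. But these two masses sum to $1$. ∎

### 7.3 Near criticality

Assume $m\le2$ and put $b=\beta^2/2$. With probability at least $b$, the vertex $x_j$ has no side child, and $W_j=E$. With probability at least $b$, it has a single side child which is a leaf, and $W_j=E-1/E$.

Consider $\mathsf K_j\mathsf U_\iota\mathsf K_{j+1}\mathsf U_\iota\mathsf K_{j+2}$ with $j+2<n$. It is a convex combination of contractions. One of these, with weight $4b^3$, has $W_{j+1}=E$, and $W_j,W_{j+2}$ uniform on $\{E,E-1/E\}$. The middle matrix $g=\iota\Phi_{j+1}$ has $g_{21}=E$, so Lemma 12(ii) applies with $t=1/|E|$.

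Each such block therefore has norm at most $\rho_1=1-4b^3(1-\rho)<1$, for every $E$. By (14) and (15), the left side of (12) is at most $C(m\rho_1^{1/12})^n$. This proves (a).

### 7.4 High energies

By bipartite symmetry we take $E>0$. Fix a large even integer $k$. Call a tree *bushy* if its generation sizes satisfy $Z_j\ge k$ for $k/2\le j<k$. Call $x_j$, for $j<n$, *marked* if one of its side subtrees is bushy.

Since $Z_j$ grows exponentially on survival, the probability $p_k$ of being bushy tends to $p$. For $0<t<1$,
$$m^n\,\widehat{\mathbb E}\,t^{\#\text{marks}}\le(\varphi'(1-p_k)+tm)^n .$$
As $\varphi'(q)<1$, there is $\kappa\in(0,1)$, independent of all large $k$, such that
$$m^n\,\widehat{\mathbb P}(\text{fewer than }\kappa n\text{ marks})\le e^{-\kappa n}.\tag{16}$$

Put $\alpha_R=\mathbb P(|G^R(o,o)|>1)$.

**Lemma 13.** *There are numbers $a_k$ with $a_k^{1/k}\to0$ and the following property. For each large even $k$ there is $\alpha_*>0$ such that, if $E$ is large and $\alpha_{R'}\le\alpha_*$ for all $R'<R$, then for $j<n$ with $j\le R-k-2$:*

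(i) *given whether $x_j$ is marked, $W_j<E/2$ has probability at most $a_k$;*

(ii) *given that $x_j$ is marked, $W_j$ lies in any fixed interval of length $E^{-2k-2}$ with probability at most $a_k$.*

*The threshold for $E$ does not depend on $R$, $n$ or $j$.*

*Proof.* A side subtree is cut at depth at least $k+1$. Outside an event of probability at most $m^{k+1}\alpha_*$, all its values $\Gamma_w$ at depth $k+1$ have modulus at most $1$. Restrict its first $k+1$ generations to a finite set of shapes, of probability as close to $1$ as we wish. The Neumann series then shows that its root Green function is
$$-\sum_{i=0}^kw_iE^{-2i-1}+O(E^{-2k-2}),$$
where $w_i$ is the number of closed walks of length $2i$ from its root. The $w_i$ are integers. So for large $E$, an interval of length $E^{-2k-2}$ is compatible with at most one vector $(w_i)$.

The difference $w_i-Z_i$ is determined by the tree up to depth $i-1$. Given that tree, if $Z_{i-1}\ge k$, then $Z_i$ takes any prescribed value with probability at most $C/\sqrt k$. This is the Kolmogorov–Rogozin inequality, as $N$ is not constant. So a tree is bushy with prescribed $(w_i)$ with probability at most $(C/\sqrt k)^{k/2}$.

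Set $a_k=(4/p)(C/\sqrt k)^{k/2}$, and make the two discarded events sufficiently unlikely. For (ii), condition on which side subtrees are bushy, and on all side subtrees except one bushy one.

For (i), $W_j<E/2$ requires more than $E/2$ side children, or a side child with $|\Gamma_w|>1$. The probability of this tends to $0$ as $E\to\infty$ and $\alpha_*\to0$. ∎

**The hypothesis of Lemma 13 holds for all $R$.** For this step take $n=\lceil(2k+4)/\kappa\rceil$. For $k$ large, $e^{-\kappa n}+nm^na_k\le1/2$. We prove $\alpha_R\le\alpha_*$ by induction on $R$, for all large $E$. For $R\le n+k+2$ this holds because $\alpha_R\to0$ as $E\to\infty$.

Let $R$ be larger. Outside an event of probability $\alpha_*/2$, all vertices of depth less than $n$ have at most $\sqrt E/2$ children. By (1), such a vertex with $|\Gamma_v|>1$ has a child with $|\Gamma_w|\ge\sqrt E+2$. So $|\Gamma_o|>1$ produces a path on which $s_j=-1/\Gamma_{x_j}$ satisfies $|s_j|<1$ for $j\le n$, and
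$$|W_j|\ge\sqrt E+1,\qquad s_{j+1}=1/(W_j-s_j)\qquad(j<n).$$
These maps send $[-1,1]$ into itself with Lipschitz constant $1/E$. Hence $s_j$ lies in an interval of length $2E^{-j}$ determined by $W_0,\dots,W_{j-1}$.

A path with at least $\kappa n$ marks has a mark at some $j\ge2k+3$. Given the other $W_i$, the value $s_j$ is $W_j$ plus a constant. By Lemma 13(ii), the probability that $x_j$ is marked and $s_j$ lies in the required interval is at most $a_k$.

The event $|s_n|<1$ is independent of the marks and of $W_0,\dots,W_{n-1}$, and has probability $\alpha_{R-n}\le\alpha_*$. Using (16) for the other paths,
$$\alpha_R\le\alpha_*/2+\alpha_*(e^{-\kappa n}+nm^na_k)\le\alpha_* .$$

**Proof of (12).** Now let $n\le R$ be arbitrary. By (14) and (16), paths with fewer than $\kappa n$ marks contribute at most $Ce^{-\kappa n}$.

For the other paths, condition on the set of marks. Cut $x_0,\dots,x_{n-k-2}$ into blocks of length $\ell=\lceil2(2k+5)/\kappa\rceil$. At least $\kappa n/(2\ell)-O_k(1)$ blocks contain $2k+5$ or more marks.

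In such a block, let $j$ and $j'$ be the first and last marks, and put $g=\iota\Phi_{j+1}\cdots\Phi_{j'-1}$. By Lemma 13(i), with probability at least $1-\ell a_k$ all intermediate $W_i$ are at least $E/2$. In that case, for large $E$,
$$|g_{21}|\ge(E/2-1)^{2k+3}\ge2E^{2k+2}.$$
By Lemmas 12(i) and 13(ii), the factor of (15) belonging to this block has norm at most $2\sqrt{a_k}+\ell a_k$. Since $\ell=O(k)$ and $a_k^{1/k}\to0$, we may fix $k$ so that this is at most $(2m)^{-8\ell/\kappa}$.

Then $\widehat{\mathbb E}[\|\Phi\|^{-1}\mid\text{marks}]\le C(2m)^{-4n}$. By (14), these paths contribute at most $C2^{-n}$. This proves (12), and hence (b). ∎
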